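# Strong approximation of the Airy$_\beta$ line ensemble by the Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gorin and Zhang proved that the height function of the Airy$_\beta$ line ensemble, tested against spatially continuous densities, converges in moments to a Gaussian free field. For every $\beta>0$ we couple the ensemble with a single free field so that the two agree down to the interparticle scale, up to an error of order one with exponential tails. We deduce the exact rate of convergence in $H^{-s}$ for $0<s<1$, and the leading order of the space-time maximum. We extend the convergence to test measures of finite Green energy, a condition that is necessary for positive measures. We also prove the mean and variance asymptotics predicted by Gorin and Zhang.

## 1. Introduction

### Notation

Fix $\beta>0$. Let $\mathcal A_1\ge\mathcal A_2\ge\cdots$ be the Airy$_\beta$ line ensemble, normalized as in [GXZ, GZ], and let $\mathcal N(t,x)=\#\{i:\mathcal A_i(t)>x\}$. Put
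$$\rho(dx)=\tfrac1\pi\sqrt{|x|}\,1_{x<0}\,dx,\quad F(x)=\rho(x,\infty)=\tfrac2{3\pi}|x|^{3/2}1_{x<0},\quad \kappa=\tfrac1\beta-\tfrac12,\quad \sigma=\sqrt{\tfrac2{\beta\pi}}.$$
We use three centerings:
$$H=\mathcal N-\mathbb E\mathcal N,\qquad D=\mathcal N-F,\qquad h=D-\tfrac\kappa2 1_{x<0}.$$

Let $\Phi$ be the Dirichlet Gaussian free field (GFF) of the upper half-plane $\mathbb H$, pulled back by $(t,x)\mapsto t/2+i\sqrt{-x}$ and extended by zero to $x\ge0$. For $z=(t,x)$ and $z'=(t',x')$ with $x,x'<0$, its covariance is
$$G(z,z')=\frac1{4\pi}\log\frac{\tau^2+(\sqrt{|x|}+\sqrt{|x'|})^2}{\tau^2+(\sqrt{|x|}-\sqrt{|x'|})^2},\qquad \tau=\frac{|t-t'|}2.$$
The Green energy of a measure is $\mathcal E(\nu)=\iint G\,d\nu\,d\nu$.

For a field $f$ and $0<\eta\le\frac12$, write $z_\eta=(\eta^{-1/2}t,\eta^{-1}x)$, $f_\eta(z)=f(z_\eta)$ and $n=\eta^{-3/2}$. The field $\Phi_\eta$ has the law of $\Phi$. A complex second argument denotes the Poisson average in space:
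$$f(t,w)=\frac1\pi\int f(t,x)\operatorname{Im}\frac1{x-w}\,dx,\qquad w\in\mathbb H.$$
Finally, set
$$L(w)=|w|^{1/2}\operatorname{Im}w,\qquad \delta(x)=(1+|x|)^{-1/2},\qquad \ell(r)=\log(2+r).$$
For $x<0$, $\delta(x)$ is the order of the particle spacing, and $L(x+iy)$ is the order of the number of particles over which the Poisson kernel averages.

We write $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm. Constants may depend on $\beta$.

### Previous results

Gorin and Zhang [GZ] proved that $\langle H_\eta,\nu\rangle\to\sigma\langle\Phi,\nu\rangle$ in joint moments. Their measures $\nu$ have a density that is continuous in $x$ and exponentially bounded, and they are either carried by one time or integrable in time. Dimitrov, Fu and Zhou [DFZ] independently treated $\beta=2$ and densities in $C_c(\mathbb R^2)$. Neither theorem gives a rate or convergence in a function space.

Gorin and Zhang also predict the constant term of $\mathbb E\mathcal N$ and the leading term of $\operatorname{Var}\mathcal N$ [GZ, (1.3)–(1.4)]. They note that these are known for $\beta=1,2$ [CC, BGS].

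For finite $\beta$-ensembles at a single time, there are an optimal local law and a logarithmic central limit theorem [BMP], strong approximations based on tridiagonal models [LP], and the leading order of the maximum [BLZ]. Keles [Ke] found the leading order of the space-time maximum for finite Dyson Brownian motion with $\beta=2$, using determinantal structure.

### New results

**Theorem 1 (strong approximation).** For every $\beta>0$, the ensemble $\mathcal A$ and the field $\Phi$ can be constructed on one probability space so that, for all $p\ge2$, $t,x\in\mathbb R$ and $w\in\mathbb H$,
$$\|h(t,w)-\sigma\Phi(t,w)\|_p\le Cp\,\frac{\ell(L(w))^2}{L(w)},\tag{1}$$
$$\|h(t,x)-\sigma\Phi(t,x+i\delta(x))\|_p\le Cp.\tag{2}$$

The error in (2) cannot tend to zero as $x\to-\infty$, because $\mathcal N$ is integer valued. Theorems 2 and 3 refer to this coupling.

For a bounded open interval $J$, let $\|f\|_{H^{-s}(J)}$ be the supremum of $|\langle f,\phi\rangle|$ over $\phi\in C_c^\infty(J)$ with $\|\phi\|_{H^s(\mathbb R)}\le1$.

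**Theorem 2 (sharp rate).** Fix $J$ and $0<s<1$. Uniformly in $t$, $\eta$ and $p\ge2$,
$$\Big\|\,\|(H_\eta-\sigma\Phi_\eta)(t,\cdot)\|_{H^{-s}(J)}\Big\|_p\le Cp\,\eta^{3s/2}.$$
If $J$ meets $(-\infty,0)$, then under every coupling the left side is at least $c\,\eta^{3s/2}$ for small $\eta$. Moreover, for $\phi\in C^2_c(J)$,
$$\|\langle(H_\eta-\sigma\Phi_\eta)(t,\cdot),\phi\rangle\|_p\le Cp\,\|\phi\|_{C^2}\,\eta^{3/2}\log^2(1/\eta).$$

Call a signed measure $\nu$ on $\mathbb R^2$ *admissible* if $|\nu|$ does not charge the line $x=0$ and, for some $\lambda>0$,
$$\int_{x<0}\ell(|x|)\,d|\nu|+\int_{x>0}e^{-\lambda x}\,d|\nu|<\infty.$$

**Theorem 3 (finite energy).** Let $\nu$ be admissible, and let $\eta\to0$.

(a) If $\mathcal E(|\nu|)<\infty$, then $\langle H_\eta-\sigma\Phi_\eta,\nu\rangle\to0$ in every $L^p$, $p<\infty$. If moreover $\nu$ is carried by $\{x<0\}$, then $\mathbb E e^{\langle H_\eta,\nu\rangle}\to e^{\sigma^2\mathcal E(\nu)/2}$.

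(b) If $\nu\ge0$ and $\mathcal E(\nu)=\infty$, then $\langle H_\eta,\nu\rangle$ is not tight.

All test measures of [GZ] satisfy the hypothesis of (a), since $G$ is largest at equal times. So (a) contains their main theorem. It also covers circle averages, time averages at a fixed level $x<0$, and Frostman measures on compact fractals in $\{x<0\}$.

**Theorem 4 (the predictions of [GZ]).** As $x\to-\infty$,
$$\mathbb E\mathcal N(t,x)=\frac2{3\pi}|x|^{3/2}+\frac1{2\beta}-\frac14+o(1),\qquad \operatorname{Var}\mathcal N(t,x)=\frac{3\log|x|}{2\beta\pi^2}+O\big(\sqrt{\log|x|}\big).$$

**Theorem 5 (maximum).** Let $\mathcal K=[t_1,t_2]\times[x_1,x_2]$ with $x_1<x_2<0$. Put $d=2$ if $t_1<t_2$, and $d=1$ if $t_1=t_2$. Then
$$\sup_{\mathcal K}H_\eta=\frac1\pi\sqrt{\frac{2d}\beta}\,\log n+O_{\mathbb P}\big(\sqrt{\log n}\,\log\log n\big).$$

### Method

We do not use the moment formulas of [GZ]. We write $h$ as a stochastic integral plus a small drift, using the method of characteristics as in [HL, AH, HZ].

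The main step turns the Brownian motions attached to the moving particles into a white noise. It matches the Haar basis of the random particle configuration with that of $\rho$, in the spirit of the dyadic scheme of [KMT].

Theorems 3 and 4 also require that the order-one error average out. For this we combine a Mermin–Wagner entropy argument, in the form of [FP], with monotonicity of the dynamics.

## 2. Inputs and basic estimates

### Cited results

**(I1) Dyson Brownian motion.** Put $\epsilon=N^{-1/3}$ and $\alpha(x)=\epsilon^{-1}+\epsilon x/2$. Consider $x_1\ge\dots\ge x_N$ solving
$$dx_i=\sqrt{2/\beta}\,dB_i+\sum_{j\ne i}\frac{dt}{x_i-x_j}-\alpha(x_i)\,dt.\tag{3}$$
For every $\beta>0$ and every ordered initial condition there is a unique strong solution, and its drift terms are locally integrable [CL]. It is a gradient diffusion, reversible for the Gaussian $\beta$-ensemble
$$P_N(d\mathbf x)\propto\prod_{i<j}|x_i-x_j|^\beta\, e^{-\beta\sum_i(x_i/\epsilon+\epsilon x_i^2/4)}\,d\mathbf x.$$
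The stationary solution converges in law to $\mathcal A$, locally uniformly in $(i,t)$ ([GXZ]; [HZ, Theorem 1.2]).

Equation (3) preserves the coordinatewise order. Indeed, if $\mathbf x,\tilde{\mathbf x}$ are driven by the same noise and $d_i=x_i-\tilde x_i$, then
$$\frac12\frac d{dt}\sum_i(d_i^+)^2\le-\sum_{i<j}\frac{(d_i^+-d_j^+)(d_i-d_j)}{(x_i-x_j)(\tilde x_i-\tilde x_j)}\le0.$$

Let $\mu_t=\sum_i\delta_{x_i(t)}$, with counting function $\mathcal N^N$. Let $\rho^N\le\rho$ be the measure with density $\pi^{-1}(-x-\epsilon^2x^2/4)^{1/2}$ on $[-4\epsilon^{-2},0]$. Define
$$D^N(t,x)=(\mu_t-\rho^N)(x,\infty),\qquad \Delta^N_t(w)=-\int\frac{D^N(t,x)}{(x-w)^2}\,dx.$$
For finite $N$ we have $\Delta^N_t(w)=\int(x-w)^{-1}d(\mu_t-\rho^N)$. We allow $N=\infty$, meaning $D^\infty=D$. We omit $N$ and $t$ when they are clear.

**(I2) Local law** [BMP, Theorem 1.1, Remark 1.3, Corollary 1.6]. For finite $N$, $p\ge1$, $x\in[-4\epsilon^{-2},0]$, $0<y\le c\epsilon^{-2}$ and $0\le r\le\epsilon^{-2}$,
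$$\|\Delta^N(x+iy)\|_p\le C\sqrt p/y,\qquad P_N(x_1>r)\le Ce^{-cr^{3/4}}.$$

**(I3) Stochastic Airy operator** [RRV]. The numbers $-\mathcal A_i(0)$ are distributed as the eigenvalues of $-\partial_s^2+s+\frac2{\sqrt\beta}b'(s)$ on $\mathbb R_+$, where $b$ is a Brownian motion. The count $\mathcal N(0,x)$ is the number of explosions of
$$dq=(s+x-q^2)\,ds+\tfrac2{\sqrt\beta}\,db,$$
started and restarted at $+\infty$. Also, $\log\mathbb P(\mathcal A_1(0)>x)\sim-\frac23\beta x^{3/2}$ as $x\to\infty$.

We note two consequences. First, each eigenvalue is strictly increasing in $b(1)$ when the orthogonal part of the noise is fixed, so the law of $\mathcal A_i(0)$ has no atoms. Second, a restart at time $s$ replaces $x$ by $x+s$. The strong Markov property therefore gives, for a constant $x_0$,
$$\mathbb P(\mathcal N(t,x)\ge k)\le\mathbb P(\mathcal A_1(0)>x)^k\le e^{-ckx^{3/2}},\qquad x\ge x_0.\tag{4}$$

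**(I4) Gaussian maxima** [Ac, Theorem 1.1]. Let $Y^y$, $y>0$, be centered Gaussian fields on $[0,1]^d$. Suppose that $\operatorname{Cov}(Y^y_z,Y^y_{z'})=-\log\max(y,|z-z'|)+O(1)$, and that $\mathbb E(Y^y_z-Y^y_{z'})^2\le C|z-z'|/y$ for $|z-z'|\le y$. Then, as $y\to0$,
$$\max Y^y=\sqrt{2d}\log(1/y)+O_{\mathbb P}(\log\log(1/y)).$$

We also use the Burkholder–Davis–Gundy (BDG) inequality for continuous martingales in the form $\|M\|_p\le C\sqrt p\,\|\langle M\rangle\|_{p/2}^{1/2}$, $p\ge2$ [BY].

### Counting estimates

With principal square roots,
$$\int\frac{\rho(dx)}{(x-w)(x-w')}=\frac1{\sqrt w+\sqrt{w'}}.\tag{5}$$
In particular, for $y=\operatorname{Im}w$,
$$\Lambda(w):=y\operatorname{Im}\sqrt w=\int\frac{y^2}{|x-w|^2}\,\rho(dx)\le L(w).$$

**Lemma 6.** There are constants $K_p$ such that, for all large $N\le\infty$, $p\ge1$ and $x<x'\le\infty$,
$$\|D^N(x)-D^N(x')\|_p\le K_p\,\ell(\rho[x,x']).\tag{6}$$
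For $w=x+iy\in\mathbb H$,
$$\|D^N(w)-D^N(x)\|_p+y\|\Delta^N(w)\|_p+y^2\|\partial_w\Delta^N(w)\|_p\le CK_p\,\ell(\Lambda(w)).\tag{7}$$
For $N=\infty$ one may take $K_p=C\sqrt p$, and
$$\|\mathcal N(t,x)\|_p\le Cp\,x^{-3/2},\qquad x>0.\tag{8}$$

*Proof.* First let $N<\infty$. For $w=x+iy$ and real $\xi$,
$$\arg(w-\xi)-\pi1_{\xi>x}=-y\operatorname{Re}\frac1{\xi-w}+O\Big(y\operatorname{Im}\frac1{\xi-w}\Big).$$
Integrating against $\mu-\rho^N$ gives a Pleijel-type inequality,
$$|D(w)-D(x)|\le Cy|\Delta(w)|+C\Lambda(w).$$

Suppose $-4\epsilon^{-2}\le x<x'\le0$, and take $y=\delta(x)$. By (I2), replacing $x,x'$ by $x+iy,x'+iy$ costs $C\sqrt p$ in $L^p$. Join these two points by a path that rises to height $\min(y+x'-x,c\epsilon^{-2})$, runs horizontally, and descends. Since $\pi|\nabla D(w)|=|\Delta(w)|$, (I2) bounds the increment along the path by
$$C\sqrt p\,\ell((x'-x)/y)\le C\sqrt p\,\ell(\rho[x,x']).$$
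This proves (6) in this range with constant $C\sqrt p$. The bound passes to $N=\infty$ by Fatou's lemma.

By monotonicity of the counting function and reflection symmetry of $P_N$, the remaining cases of (6) reduce to bounding $\|\mathcal N^N(0)\|_p$. For $0<r\le c\epsilon^{-2}$ we have $\mu[0,r]\le2r|\Delta(ir)|+2\Lambda(ir)$. Hence
$$\|\mu[0,r]\|_p\le C(\sqrt p+r^{3/2}),$$
and this also passes to $N=\infty$. For finite $N$, split according to the dyadic size of $x_1$, and use the trivial bound $N$ when $x_1>c\epsilon^{-2}/2$. The tail bound in (I2) gives $\sup_N\|\mathcal N^N(0)\|_p<\infty$.

For $N=\infty$, (4) gives (8) for $x\ge x_0$. Taking $r=x_0+p^{1/3}$ yields $\|\mathcal N(0)\|_p\le C\sqrt p$. This completes (6) and (8).

For (7), use the integrals defining the three quantities, with $D(\xi)$ replaced by $D(\xi)-D(x)$. This is allowed because $\int(\xi-w)^{-k}d\xi=0$ for $k\ge2$. The $\rho$-mass between $x$ and $\xi$ is at most $\Lambda(w)|\xi-w|^2/y^2$, so
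$$\|D(\xi)-D(x)\|_p\le K_p\big(\ell(\Lambda(w))+2\log(|\xi-w|/y)\big).$$
Minkowski's inequality finishes the proof. ∎

### Poisson averages of the free field

**Lemma 7.** With $\zeta=\sqrt w$, $\zeta'=\sqrt{w'}$ and $\tau=|t-t'|/2$,
$$\Gamma:=\mathbb E\,\Phi(t,w)\Phi(t',w')=\frac1{2\pi}\log\left|\frac{\tau+\zeta+\zeta'}{\tau+\zeta+\overline{\zeta'}}\right|.\tag{9}$$
Moreover, $\|\nabla_w\Phi(t,w)\|_2\le C/\operatorname{Im}w$. If $x=\operatorname{Re}w$ and $x'=\operatorname{Re}w'$ are negative, then $0\le\Gamma\le G(z,z')+C$.

*Proof.* For $\tau>0$, the right side of (9) is bounded, is harmonic in each of $w$ and $w'$, and has boundary values $G$. This proves (9), and the case $\tau=0$ follows by monotone convergence.

Write $\zeta=a+ib$ and $\zeta'=a'+ib'$. On the diagonal, the mixed second derivatives of (9) in $\zeta,\zeta'$ are $O(a^{-2})$. Since $|d\zeta/dw|=1/(2|\zeta|)$ and $2a|\zeta|\ge\operatorname{Im}w$, the gradient bound follows.

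Finally, $\Gamma=\frac1{4\pi}\log(1+4bb'/Q)$ with $Q=(\tau+a+a')^2+(b-b')^2$. Put $r=\sqrt{|x|}$ and $r'=\sqrt{|x'|}$. Then $0\le b-r\le a$ and $0\le b'-r'\le a'$. These imply $\tau^2+(r-r')^2\le CQ$ and $bb'\le2rr'+CQ$, which gives the last claim. ∎

By dominated convergence, pairings of $\Phi$ with finite-energy measures are $L^2$ limits of pairings of its Poisson averages. Thus any centered Gaussian family with covariance (9) is the family of Poisson averages of a copy of $\Phi$ on the same probability space.

## 3. A stochastic representation

Fix $t\in\mathbb R$ and $w\in\mathbb H$. For $s\le t$, define
$$w_s=\Big(\sqrt w+\frac{t-s}2\Big)^2,\qquad y_s=\operatorname{Im}w_s,\qquad \Lambda_s=\Lambda(w_s),\qquad g_s(x)=\operatorname{Im}\frac1{x-w_s}.$$
Then $\dot w_s=-\sqrt{w_s}$. With $b=\operatorname{Im}\sqrt w$ we have $\Lambda_s=by_s$ and $\dot\Lambda_s=-b^2$. Hence, for $f\ge0$,
$$\int_{-\infty}^t f(\Lambda_s)\frac{ds}{y_s^2}=\int_{\Lambda(w)}^\infty f(r)\frac{dr}{r^2}.\tag{10}$$

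**Proposition 8.** The ensemble $\mathcal A$ can be realized as an adapted process on a filtered space carrying independent two-sided Brownian motions $B_i$, so that for all $t_0<t$ and $w\in\mathbb H$, almost surely,
$$\pi h(t,w)-\pi h(t_0,w_{t_0})=\sqrt{\frac2\beta}\sum_i\int_{t_0}^t g_s(\mathcal A_i(s))\,dB_i(s)-\int_{t_0}^t\operatorname{Im}\Big(\kappa\Delta_s'+\frac12\Delta_s^2\Big)(w_s)\,ds.\tag{11}$$
The last integral has $L^p$ norm at most $Cp\,\ell(\Lambda(w))^2/\Lambda(w)$.

*Proof.* For finite $N$, put
$$X_s(w)=\int\log(w-x)\,d(\mu_s-\rho^N),\qquad S=\sum_i\frac1{x_i-w},\qquad q(w)=\alpha(w)+\int\frac{\rho^N(dx)}{x-w}.$$
Then $\operatorname{Im}X=\pi D$, $X'=-\Delta$ and $S+\alpha=q+\Delta$. The semicircle equation reads $q^2=\alpha^2-\epsilon^{-2}=w+\epsilon^2w^2/4$.

Apply Itô's formula at fixed $w$. The second-order term contributes $-S'/\beta$, the interaction contributes $(S'-S^2)/2$, and the confinement contributes $-\alpha S-\epsilon^{-2}/2$. The total drift is $-\kappa S'-\frac12\Delta^2-q\Delta$. Along the characteristic this gives
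$$dX_s(w_s)=\sqrt{\frac2\beta}\sum_i\frac{dB_i}{x_i-w_s}-\Big[\kappa\Delta'+\frac{\Delta^2}2+\kappa\Big(q'-\frac\epsilon2\Big)+(q-\sqrt{w_s})\Delta\Big]ds.\tag{12}$$

Take a subsequential limit $(\mathcal A,B)$ of the stationary particles together with their Brownian motions, and use a Skorokhod representation. Future increments of $B$ remain independent of the past of $(\mathcal A,B)$.

By Lemma 6 and dominated convergence, $D^N(s,x)$, $D^N(s,w)$, $\Delta^N_s(w)$, $\partial_w\Delta_s^N(w)$ and the time integrals in (12) converge in every $L^p$. The stochastic integrals converge for each fixed $i$ [KP]. In the imaginary part of (12), the sum over large $i$ is uniformly small in $L^2$. This follows from $g_s(x)=O(x^{-2})$ and $\|\mathcal N^N(s,x)\|_2\le C(1+|x|)^{3/2}$.

Finally, $q\to\sqrt w$, and $-\kappa q'(w_s)\,ds$ tends to $\kappa\,d\log\sqrt{w_s}$. Since $\pi h(s,w)=\pi D(s,w)-\kappa\arg\sqrt w$, taking imaginary parts gives (11).

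By (7), the last integrand in (11) has $L^p$ norm at most $Cp\,\ell(\Lambda_s)^2/y_s^2$. Now apply (10). ∎

## 4. The coupling: proof of Theorem 1

### Step 1. Construction of the field

The map $F$ sends $\rho$ to Lebesgue measure on $[0,\infty)$. Let $m_s=\sum_i\delta_{F(\mathcal A_i(s))}$; particles on the positive axis are sent to $0$. By (6), every interval $I=[u,u')\subset[0,\infty)$ satisfies
$$\|m_s(I)-|I|\|_p\le C\sqrt p\,\ell(|I|).\tag{13}$$

Let $I$ range over the dyadic intervals $[k2^j,(k+1)2^j)$, with $j\in\mathbb Z$ and $k\ge0$, and let $I_\pm$ be the two halves of $I$. The functions $e_I=|I|^{-1/2}(1_{I_+}-1_{I_-})$ form an orthonormal basis of $L^2[0,\infty)$. With $m_\pm=m_s(I_\pm)$, set
$$\hat e_{I,s}=\sqrt{\frac{m_+m_-}{m_++m_-}}\Big(\frac{1_{I_+}}{m_+}-\frac{1_{I_-}}{m_-}\Big),$$
and set $\hat e_{I,s}=0$ if $m_+m_-=0$.

The nonzero $\hat e_{I,s}$ form an orthonormal basis of $L^2(m_s)$. Indeed, dyadic conditional expectations converge to the identity at small scales. They converge to zero at large scales, because $m_s$ has infinite mass.

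Add independent Brownian motions $\tilde B_I$ to the space, and define
$$dW_I(s)=\sum_i\hat e_{I,s}(F(\mathcal A_i(s)))\,dB_i(s)+1_{\{\hat e_{I,s}=0\}}\,d\tilde B_I(s).$$
By Lévy's characterization, the $W_I$ are independent Brownian motions. They do not depend on $(t,w)$.

Given $(t,w)$, define $\tilde g_s$ on $[0,\infty)$ by $\tilde g_s(F(x))=g_s(x)$ for $x\le0$. Put
$$c_I(s)=\int\tilde g_se_I\,du,\qquad \hat c_I(s)=\int\tilde g_s\hat e_{I,s}\,dm_s,\qquad \Phi(t,w)=\frac1{\sqrt\pi}\sum_I\int_{-\infty}^tc_I(s)\,dW_I(s).$$
The $c_I$ are deterministic, so this family is Gaussian. By Parseval's identity and (5), its covariance is
$$\frac1{2\pi}\int_0^\infty\operatorname{Re}\Big[\frac1{r+\tau+\zeta+\overline{\zeta'}}-\frac1{r+\tau+\zeta+\zeta'}\Big]dr,$$
which equals (9). This constructs the GFF.

Expand $\tilde g_s$ in the basis $\hat e_{I,s}$. The sum of stochastic integrals in (11) then equals $\sum_I\int_{t_0}^tc_I\,dW_I+M_1+M_2$, where
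$$M_1=\sum_i\int_{t_0}^t\big(g_s(\mathcal A_i)-g_s(0)\big)1_{\mathcal A_i>0}\,dB_i,\qquad M_2=\sum_I\int_{t_0}^t(\hat c_I-c_I)\,dW_I.$$

### Step 2. The error martingales

We claim that
$$\Big\|\frac{d\langle M_1\rangle}{ds}\Big\|_{p/2}+\Big\|\frac{d\langle M_2\rangle}{ds}\Big\|_{p/2}\le Cp\,\frac{\ell(\Lambda_s)^3}{y_s^2\Lambda_s}.\tag{14}$$
Fix $s$ and drop it from the notation.

For $x>0$ we have $|g(x)-g(0)|\le y^{-1}\min(1,x/|w|)$. By (8), the first term in (14) is at most
$$\frac1{y^2}\int_0^{|w|}\frac{2x}{|w|^2}\|\mathcal N(x)\|_{p/2}\,dx\le\frac{Cp}{y^2|w|^{3/2}}\le\frac{Cp}{y^2\Lambda}.$$

For the second term, let $V_I=\int_I|\tilde g'|\,du$. The total variation of $\tilde g$ is at most $2/y$. Also,
$$\int|\tilde g'|^2du\le\frac\pi{y^2}\int_{-\infty}^0\frac{dx}{|x-w|^2\sqrt{|x|}}=\frac{\pi^2\operatorname{Im}\sqrt w}{y^3|w|}\le\frac{\pi^2}{y^2\Lambda}.$$
These two bounds and Cauchy–Schwarz give
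$$\sum_{|I|=2^j}V_I^2\le Cy^{-2}\min(1,2^j/\Lambda).\tag{15}$$

Next we show that, for $|I|\ge2$,
$$\|\hat c_I-c_I\|_p\le C\sqrt p\,\ell(|I|)\,|I|^{-1/2}V_I.\tag{16}$$
Neither coefficient changes when a constant is subtracted from $\tilde g$, so we may assume $|\tilde g|\le V_I$ on $I$. Put
$$k=|I|/2,\qquad \omega=|m_+-k|+|m_--k|,\qquad \xi_\pm=\int_{I_\pm}\tilde g\,(dm-du).$$
By (13) and integration by parts, $V_I\|\omega\|_p+\|\xi_\pm\|_p\le C\sqrt p\,\ell(|I|)V_I$. There are two cases.

- If $\omega\le k/2$, then $|\hat e_I|\le Ck^{-1/2}$ and $|\hat e_I-e_I|\le C\omega k^{-3/2}$. Hence $|\hat c_I-c_I|\le Ck^{-1/2}(|\xi_+|+|\xi_-|+\omega V_I)$.
- If $\omega>k/2$, Cauchy–Schwarz gives $|\hat c_I|+|c_I|\le V_I\big(\sqrt{m(I)}+\sqrt{|I|}\big)\le CV_I\sqrt\omega\le Ck^{-1/2}\omega V_I$.

This proves (16). Combining it with (15),
$$\sum_{|I|\ge2}\|\hat c_I-c_I\|_p^2\le\frac{Cp}{y^2}\sum_{j\ge1}j^22^{-j}\min(1,2^j/\Lambda)\le Cp\,\frac{\ell(\Lambda)^3}{y^2\Lambda}.$$

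For the remaining intervals, Bessel's inequality on each dyadic interval $J$ of length one gives
$$\sum_{I\subseteq J}(\hat c_I^2+c_I^2)\le(m(J)+1)V_J^2.$$
By (13) and (15), the sum over $J$ has $L^{p/2}$ norm at most $C\sqrt p/(y^2\Lambda)$. This proves (14).

### Step 3. Conclusion

By BDG, (14) and (10), uniformly in $t_0$,
$$\|M_1\|_p+\|M_2\|_p\le Cp\,\ell(\Lambda(w))^{3/2}/\Lambda(w).$$

Let $T=t-t_0\to\infty$. Then $\operatorname{Re}w_{t_0}\asymp T^2$ and $y_{t_0}\asymp T$. Split the Poisson integral for $h(t_0,w_{t_0})$ at $\frac12\operatorname{Re}w_{t_0}$. The left part is $O(T^{-1}\log T)$ in $L^p$ by (6), and the right part tends to zero by (8). So Proposition 8 shows that $R=h-\sigma\Phi$ satisfies
$$\|R(t,w)\|_p\le Cp\,\ell(\Lambda(w))^2/\Lambda(w).$$
If $\operatorname{Re}w\le0$, then $\Lambda(w)\asymp L(w)$, and (1) follows.

In the quadrant $\{\operatorname{Re}w>0\}\cap\mathbb H$, the $L^p$-valued harmonic function $R(t,\cdot)$ has norm $O(\ell(|w|))$, by (6) and (9). It extends continuously to $x>0$, with value $\mathcal N(t,x)$. It is therefore the Poisson integral of its boundary values. By (8) and the case already proved, these have norm at most $Cp\,\ell(|w|)^2|w|^{-3/2}$.

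Map the quadrant to $\mathbb H$ by $w\mapsto w^2$. The Poisson integral of $\ell(|\xi|)^2|\xi|^{-3/4}$ at $w^2$ is at most $C\ell(|w|)^2|w|^{-3/2}$, as one sees by splitting at $|\xi|=|w|^2/2$. Since $L(w)\le|w|^{3/2}$ and $\ell(r)^2/r$ is decreasing, (1) holds in the quadrant too.

Finally, $L(x+i\delta(x))\asymp1$, so (1) and (7) imply (2). ∎

## 5. Proof of Theorem 2

Since $H-\sigma\Phi=R-\mathbb ER$, it suffices to prove the upper bounds for $R$. We omit $t$.

**Upper bounds.** Define a decreasing function $f$ by $f(r)=\ell(r)^2/r$ for $r\ge1$, and $f(r)=f(1)+\log(1/r)$ for $r<1$. We claim that $\|R(w)\|_p\le Cp\,f(L(w))$.

For $L(w)\ge1$ this is (1). Otherwise, move $w$ vertically to the point $w'$ with $L(w')=1$, so that $\operatorname{Im}w'/\operatorname{Im}w\le1/L(w)$. Then use (7) for $h$ and the gradient bound of Lemma 7 for $\Phi$. After scaling, the claim gives
$$\|R_\eta(x+iy)\|_p\le Cp\,f\big(ny\sqrt{|x|}\big).\tag{17}$$

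Let $\theta$ be an even mollifier supported in $[-1,1]$, and let $\theta_y=y^{-1}\theta(\cdot/y)$. Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. For $\phi\in C_c^\infty(J)$, set $\psi(x,y)=y\chi(y)(\phi*\theta_y)(x)$. On the real axis $\psi=0$ and $\partial_y\psi=\phi$. Green's formula gives
$$\langle R_\eta,\phi\rangle=-\iint R_\eta(x+iy)\,\nabla^2\psi\,dx\,dy.\tag{18}$$
To justify this, apply it to $R_\eta(\cdot+i\varepsilon)$ and let $\varepsilon\to0$, using (17) for domination.

The Fourier transform of $\nabla^2\psi$ in $x$ is $\hat\phi(k)(\partial_y^2-k^2)[y\chi(y)\hat\theta(yk)]$. Its modulus is at most $C|\hat\phi(k)|\,y^{-1}\min(1,y(1+|k|))$. By Plancherel's theorem,
$$\iint y^{1-2s}|\nabla^2\psi|^2\,dx\,dy\le C\|\phi\|_{H^s}^2.$$
Let $J'$ be the unit neighbourhood of $J$. Cauchy–Schwarz in (18), followed by (17), yields
$$\big\|\,\|R_\eta\|_{H^{-s}(J)}\big\|_p^2\le Cp^2\int_{J'}\int_0^\infty y^{2s-1}f\big(ny\sqrt{|x|}\big)^2dy\,dx=C'p^2n^{-2s}\int_{J'}|x|^{-s}dx.$$
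All integrals converge because $0<s<1$.

For $\phi\in C_c^2(J)$, take $\psi=y\chi(y)\phi(x)$ instead. Then $|\nabla^2\psi|\le Cy\|\phi\|_{C^2}$. On the support of $\psi$, (1) gives $\|R_\eta\|_p\le Cp\log^2n/(ny\sqrt{|x|})$. Now (18) proves the last assertion of the theorem.

**Lower bound.** In a compact subinterval of $J\cap(-\infty,0)$, choose about $c/r$ disjoint intervals $(a_k,a_k+r)$, where $r=c_0/n$. The expected number of rescaled particles in their union is at most $Cn$. So, for small $c_0$, at least half of the intervals are empty with probability at least $\frac12$.

Fix a nonzero $\psi\in C_c^\infty(0,1)$ of mean zero, and put $\psi_k=r^{-1}\psi((\cdot-a_k)/r)$. When the $k$-th interval is empty, $\langle H_\eta,\psi_k\rangle$ equals a deterministic constant. On the other hand, $\langle\Phi_\eta,\psi_k\rangle$ is Gaussian, and its variance tends uniformly to
$$-\frac1{2\pi}\iint\log|x-x'|\,\psi(x)\psi(x')\,dx\,dx'>0.$$
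Hence, under any coupling, $\mathbb E|\langle H_\eta-\sigma\Phi_\eta,\psi_k\rangle|\ge c$ for at least half of the indices.

For any choice of signs, $\phi=r^{1+s}\sum_k\pm\psi_k$ satisfies $\|\phi\|_{H^s}\le\|\phi\|_{L^2}^{1-s}\|\phi\|_{H^1}^s\le C$. Choosing the best signs gives
$$\mathbb E\|H_\eta-\sigma\Phi_\eta\|_{H^{-s}(J)}\ge cr^s.\qquad∎$$

## 6. The microscopic error averages out

For $u\in\mathbb R$, put $Z_u(t,x)=D(t,x)-D(t,x+u\delta(x))$. By (6), $\|Z_u\|_p\le C\sqrt p\,\ell(|u|)$.

**Proposition 9.** Let $z=(t,x)$ and $z'=(t',x')$ be distinct, with $x,x'<0$. For all $u,u'\in\mathbb R$, as $\eta\to0$,
$$\mathbb EZ_u(z_\eta)\to0,\qquad \mathbb E\big[Z_u(z_\eta)Z_{u'}(z'_\eta)\big]\to0.$$

*Proof.* For fixed $\eta$, these expectations are limits of their finite-$N$ versions. We may therefore work with (3), taking $N=N(\eta)$ as large as needed.

Assume $t\le t'$. Write $X=x/\eta$ and $\delta=\delta(X)$. Let $\mathbf x\sim P_N$ be the configuration at time $\eta^{-1/2}t$, and regard $Z=Z_u(z_\eta)$ as a function of $\mathbf x$.

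**Step 1. Local translations have vanishing entropy cost.** Fix $A\ge1$ and $r\in[0,A]$. Constants in this step may depend on $A$ and $u$. Put $A'=A+|u|$ and $m=\lfloor\log_2(1/\delta)\rfloor$, and define
$$v(y)=\min\Big\{1,\Big(1-\frac1m\log_2\frac{|y|}{A'}\Big)_+\Big\},\qquad V(\xi)=r\delta\,v\Big(\frac{\xi-X}\delta\Big).$$
Then $V\ge0$, $V$ vanishes outside $[X-A',X+A']$, and $|V'|\le\frac12$ for small $\eta$.

Let $T_\pm=\mathrm{id}\pm V$ act on each particle, and write $T=T_+$. Denote divided differences by $V[\xi,\xi']$, with $V[\xi,\xi]=V'(\xi)$. A change of variables gives the following identity for relative entropies:
$$\sum_\pm\operatorname{Ent}\big((T_\pm)_*P_N\mid P_N\big)=\mathbb E\Big[-\sum_i\log(1-V'(x_i)^2)-\beta\sum_{i<j}\log(1-V[x_i,x_j]^2)+\frac{\beta\epsilon}2\sum_iV(x_i)^2\Big].$$
The last sum has expectation $O(\delta^2\sqrt{|X|})=o(1)$. The other two contribute at most $C\,\mathbb E\sum_{i,j}V[x_i,x_j]^2$.

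In the coordinate $y=(\xi-X)/\delta$, consider the shells $S_0=\{|y|\le A'\}$ and $S_k=\{2^{k-1}A'<|y|\le2^kA'\}$. For a pair of points in $S_j\times S_k$ with $j\le k$, the divided difference has modulus at most $C(k-j+1)/(m2^k)$, and it vanishes if $j>m$. By (6), the number of particles in $S_k$ has $L^2$ norm at most $C2^k2^{(k-m)_+/2}$. Therefore
$$\mathbb E\sum_{i,j}V[x_i,x_j]^2\le\frac C{m^2}\sum_{j=0}^m\sum_{k\ge j}(k-j+1)^22^{-(k-j)/2}\le\frac Cm.$$
Both entropies are nonnegative. By Pinsker's inequality, the total variation distance between the laws of $T\mathbf x$ and $\mathbf x$ tends to zero.

**Step 2. A criterion for decorrelation.** Call a family $U=U_\eta(\mathbf x)$ *stable* if it is bounded in $L^2$ and $U(T\mathbf x)-U(\mathbf x)\to0$ in probability for all $A$ and $r$. We claim that $\mathbb E[ZU]\to0$ for every stable $U$.

Put $\mathsf d(y)=D(X+y\delta)-D(X)$. The map $T$ is increasing and acts as $y\mapsto y+r$ on $S_0$. In the coordinate $y$, the density of $\rho^N$ tends to $1/\pi$ locally uniformly. Hence
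$$Z(T\mathbf x)=\mathsf d(-r)-\mathsf d(u-r)+o(1),$$
with a deterministic error.

By Step 1 and stability, $Z(T\mathbf x)U(\mathbf x)$ and $Z(\mathbf x)U(\mathbf x)$ have the same subsequential limit laws. Both are bounded in $L^{4/3}$, by (6). Thus
$$\mathbb E[ZU]-\mathbb E\big[(\mathsf d(-r)-\mathsf d(u-r))U\big]\to0.$$
Average this over $r\in[0,A]$, using bounded convergence. We have
$$\frac1A\int_0^A(\mathsf d(-r)-\mathsf d(u-r))\,dr=\frac1A\Big(\int_{-A}^{u-A}\mathsf d-\int_0^u\mathsf d\Big),$$
and the right side has $L^2$ norm at most $C_u\ell(A)/A$. Letting $A\to\infty$ proves the claim.

**Step 3. Application.** The family $U=1$ is stable, which gives the first limit. If $t=t'$, then $U=Z_{u'}(z'_\eta)$ is unchanged by $T$ for small $\eta$, which gives the second limit in that case.

Now let $t<t'$. Put $X_1=x'/\eta$, $X_2=X_1+u'\delta(X_1)$, and
$$U_j(\mathbf x)=\mathbb E\big[D^N(\eta^{-1/2}t',X_j)\mid\mathbf x\big].$$
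The expectation of interest equals $\mathbb E[Z(U_1-U_2)]$. It suffices to show that each $U_j$ is stable.

We first bound $U_j$ in $L^2$. Let $w=X_j+i\delta(X_j)$, so that $\Lambda(w)\asymp1$. Follow the characteristic ending at $(\eta^{-1/2}t',w)$ back to time $\eta^{-1/2}t$, and call its position there $w_*$. The martingale in (12) has conditional mean zero. The other terms converge in $L^2$ as $N\to\infty$. So (7) and the drift bound of Proposition 8 give, for $N$ large enough,
$$\|U_j\|_2\le C+\|h(\eta^{-1/2}t,w_*)\|_2.$$
Now $\sqrt{\eta w_*}\to(t'-t)/2+i\sqrt{|x'|}$. Hence the right side is bounded, by (1) and (9).

Since (3) preserves order, $U_j$ is nondecreasing in $\mathbf x$. As $T\mathbf x\ge\mathbf x$, the variable
$$\arctan U_j(T\mathbf x)-\arctan U_j(\mathbf x)$$
is nonnegative. Its expectation tends to zero by Step 1. Together with tightness of $U_j$, this proves stability. ∎

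For $M\ge1$ and $x<0$, put $w_M=x+iM\delta(x)$, and decompose
$$h(t,x)=Q_M(t,x)+R(t,w_M)+\sigma\Phi(t,w_M),\qquad Q_M(t,x)=h(t,x)-h(t,w_M).\tag{19}$$
We have $cM\le L(w_M)\le M^{3/2}$. So (7) and (1) give
$$\|Q_M\|_p\le C\sqrt p\,\ell(M),\qquad\|R(t,w_M)\|_p\le Cp\,\ell(M)^2/M.\tag{20}$$
As $x\to-\infty$,
$$Q_M=\int Z_u\,\frac{M\,du}{\pi(u^2+M^2)}+o(1),$$
again with a deterministic error. Proposition 9 and dominated convergence now give, for fixed $M$ and distinct $z,z'$ in $\{x<0\}$,
$$\mathbb EQ_M(z_\eta)\to0,\qquad\mathbb E[Q_M(z_\eta)Q_M(z'_\eta)]\to0.\tag{21}$$

**Proof of Theorem 4.** By (19)–(21), $\limsup_{x\to-\infty}|\mathbb Eh(t,x)|\le C\ell(M)^2/M$ for every $M$. So $\mathbb Eh(t,x)\to0$, which is the formula for the mean. By (9),
$$\operatorname{Var}\Phi(t,x+i\delta(x))=\frac3{4\pi}\log|x|+O(1).$$
The formula for the variance follows from (2). ∎

**Proof of Theorem 3.** For $x>0$, (4) and (6) show that $\|h_\eta(t,x)\|_p$ tends to zero and is at most $C_{p,\lambda}e^{-\lambda x}$. So the part of $\nu$ in $\{x>0\}$ is negligible in every $L^p$. We may thus assume that $\nu$ is a finite measure on $\{x<0\}$. Evaluate (19) at $z_\eta$ and integrate against $\nu(dz)$. This gives three terms.

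(a) Finite energy implies that $|\nu|\otimes|\nu|$ does not charge the diagonal. By (20), (21) and bounded convergence, the first term tends to zero in $L^2$. It is bounded in every $L^p$, so it tends to zero in every $L^p$.

The second term has $L^p$ norm at most $Cp\,\ell(M)^2/M$.

The third term differs from $\sigma\langle\Phi_\eta,\nu\rangle$ by a centered Gaussian variable. Its variance tends to zero by Lemma 7 and dominated convergence, because the rescaled smoothing height $\eta M\delta(x/\eta)$ tends to zero.

Let $\eta\to0$ and then $M\to\infty$. We obtain $\langle h_\eta-\sigma\Phi_\eta,\nu\rangle\to0$ in every $L^p$. Subtracting the mean gives the same statement for $H_\eta$.

For the exponential moment, fix $M$ large. Then (20) and Hölder's inequality show that $\mathbb Ee^{2\langle h_\eta,\nu\rangle}$ is bounded in $\eta$. This gives the required uniform integrability.

(b) Take $M=1$. The first two terms are bounded in $L^2$. The third is a centered Gaussian variable, and its variance tends to infinity by Fatou's lemma, since $\Gamma\ge0$. ∎

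## 7. Proof of Theorem 5

By (2), $H-h$ is uniformly bounded, so we study $h_\eta$. Put $\lambda=\log n$ and $y=\lambda/n$. By (1) and (7) with $p=\lambda$, uniformly on $\mathcal K'=[t_1,t_2]\times[x_1-1,x_2]$,
$$\|h_\eta(t,x)-\sigma\Phi_\eta(t,x+iy)\|_\lambda\le C\sqrt\lambda\log\lambda.$$
Let $\mathcal G$ be a grid of mesh $n^{-5}$ in $\mathcal K'$. Since $|\mathcal G|^{1/\lambda}=O(1)$, the maximum of this error over $\mathcal G$ is $O_{\mathbb P}(\sqrt\lambda\log\lambda)$.

Set $Y_z=\sqrt{2\pi}\,\Phi_\eta(t,x+iy)$. On $\mathcal K'$ we have $\operatorname{Re}\sqrt{x+iy}\asymp y$, and $\operatorname{Im}\sqrt{x+iy}$ is bi-Lipschitz in $x$. So (9) gives
$$\operatorname{Cov}(Y_z,Y_{z'})=-\log\max(y,|z-z'|)+O(1),\qquad\mathbb E(Y_z-Y_{z'})^2\le C|z-z'|/y.$$
By (I4), the maxima of $Y$ over $\mathcal K$ and over $\mathcal K'$ both equal $\sqrt{2d}\,\lambda+O_{\mathbb P}(\log\lambda)$. By Kolmogorov's estimate and a union bound, restricting to $\mathcal G$ changes them by $o_{\mathbb P}(1)$. Since $\sigma/\sqrt{2\pi}=1/(\pi\sqrt\beta)$, the asserted formula holds for the maximum of $h_\eta$ over $\mathcal G\cap\mathcal K$ and over $\mathcal G$.

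It remains to show that $\sup_{\mathcal K}h_\eta\le\max_{\mathcal G}h_\eta+o(1)$ with high probability. We use the forward–backward argument of [LZ]. Let $\mathcal I$ be the integral over $[s,t]$ of the drift of $x_i$ in (3). By reversibility, both $x_i(t)-x_i(s)-\mathcal I$ and $x_i(s)-x_i(t)-\mathcal I$ are centered Gaussian with variance $2(t-s)/\beta$. Subtracting them and letting $N\to\infty$ gives
$$\|\mathcal A_i(t)-\mathcal A_i(s)\|_p\le C\sqrt{p\,|t-s|},$$
uniformly in $i$.

Kolmogorov's estimate, (6) and a union bound now show that the following hold with probability tending to one:

- each $\mathcal A_i$ with $i\le n^2+1$ oscillates by at most $1/n$ over each time step of the grid;
- $\mathcal N_\eta<n^2$ on $\mathcal G$.

On this event, each $(t,x)\in\mathcal K$ satisfies $\mathcal N_\eta(t,x)\le\mathcal N_\eta(t',x')$ for a grid point $(t',x')$ with $\eta/n\le x-x'\le2\eta/n$. The centering $F(\cdot/\eta)$ changes by $O(\eta)$ between $x$ and $x'$. This proves the remaining inequality. ∎
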